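\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\Ql}{\Q_\ell}
\newcommand{\G}{\Gamma}\newcommand{\g}{\mathfrak g}
\newcommand{\cF}{\mathcal F}\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\prim}{{\mathrm{prim}}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Lie}{Lie}

\title[Representations attached to an arbitrary noncongruence subgroup]
{On the $\ell$-adic representations attached to an arbitrary noncongruence subgroup}
\author{Claude}
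\date{Autonomous unpublished manuscript}
\subjclass{11F80 (Primary); 11G18 (Secondary)}

\begin{document}
\begin{abstract}
The Galois representations on the parabolic cohomology of a congruence subgroup of $PSL_2(\Z)$ break up into pieces of dimension two. We prove a converse: for every noncongruence subgroup there is a prime $p$ such that the $p$-adic representations have indecomposable summands whose dimension tends to infinity with the weight. Under a tameness condition, which can always be achieved by intersecting with a congruence subgroup, we show that in every even weight $k+2\ge10$ the image of Galois has a simple factor of type $SL_n$, $Sp_n$ or $SO_n$ with $n\ge k$. The proofs convert unbounded denominators into long Jordan blocks of inertia.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a subgroup of finite index in $PSL_2(\Z)$, with modular curve $X_\G$ defined over a number field $K$, and let $k\ge0$ be even. Write $\cF_k$ for the $k$-th symmetric power of the $\ell$-adic $H^1$ of the universal elliptic curve, and $\iota$ for the inclusion in $X_\G$ of the complement of the cusps and elliptic points. Scholl \cite{S1,S3} attached to the cusp forms of weight $k+2$ on $\G$ the representation $\rho_{\ell,k,\G}$ of $\Gal(\Qbar/K)$ on
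\[
V_k=V_k(\G)=H^1(X_\G\otimes\Qbar,\iota_*\cF_k).
\]
These representations are the realisations of a Grothendieck motive $M_{k,\G}$. They form a compatible system with rational characteristic polynomials, are symplectic and pure of weight $k+1$, and have two Hodge-Tate weights, which differ by $k+1$. If $\G'$ is the smallest congruence subgroup containing $\G$, then $V_k(\G')$ is a direct summand, and its complement is the primitive part $\rho^\prim_{\ell,k,\G}$. Let $G_{\ell,k,\G}$ be the identity component of the Zariski closure, over $\Qbar_\ell$, of the image of $\rho^\prim_{\ell,k,\G}$. We enlarge $K$ whenever convenient.

For congruence subgroups, the Hecke operators cut $V_k\otimes\Qbar_\ell$ into representations of dimension two \cite{De}. For other groups the double coset operators give nothing on the primitive part \cite{Ber}. Nevertheless, in a number of examples of small weight the representations do split into two-dimensional pieces, for less obvious reasons \cite{ALLL,LLL}. In the opposite direction, Scholl \cite{S4} proved that $G_{\ell,k,\G}=GSp_k$ for three explicit groups, of index $7$ and $9$. His proof starts from a unipotent element of inertia with a long Jordan block, found in \cite{S3} from the reduction of the three curves. In this paper we show that large images are a feature of all noncongruence subgroups.

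Say that $p$ is a \emph{denominator prime} for a cusp of $\G$ if some modular function on $\G$, holomorphic on the upper half-plane, has an expansion at that cusp with algebraic coefficients which are unbounded at a place above $p$. Calegari, Dimitrov and Tang \cite[Theorem 1.0.1, and its extension there to number fields]{CDT} proved that a modular form whose coefficients at one cusp are algebraic integers is modular for a congruence subgroup. By Eisenstein's theorem only finitely many primes occur in the denominators of a modular function. Applying both results to a generator of the function field, we see that \emph{every cusp of a noncongruence subgroup has a denominator prime}.

Call $(\G,p)$ \emph{tame} if $p$ is a denominator prime for a cusp at which the ramification index of $X_\G\to X_{\G'}$ is prime to $p$. Let $\G$ be noncongruence.
\begin{itemize}
\item If $X_\G\to X_{\G'}$ is unramified at some cusp (for instance a cusp of width one), then $(\G,p)$ is tame for some $p$.
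\item If $p$ is a denominator prime for any cusp, then $(\G\cap\G(p^a),p)$ is tame as soon as $p^a$ is at least the $p$-part of the width of that cusp.
\end{itemize}

\begin{thm}\label{local}
Let $(\G,p)$ be tame, $\ell\ne p$, and $k\ge4$ even. The image under $\rho^\prim_{\ell,k,\G}$ of a suitable inertia group at $p$ contains a unipotent element with a Jordan block of size at least $k$. All the blocks of this element have size $1$, $2$, $k$, $k+1$ or $k+2$.
\end{thm}

\begin{thm}\label{image}
Let $\G$, $\ell$ and $k$ be as in Theorem \ref{local}.

(i) The representation $\rho^\prim_{\ell,k,\G}\otimes\Qbar_\ell$ of $G_{\ell,k,\G}$ has an irreducible constituent of dimension at least $k$.

(ii) If $k\ge8$, there is such a constituent of the form $W_1\otimes W_2$, with $\dim W_1\ge k$, on which one simple factor of the Lie algebra acts as $\mathfrak{sl}(W_1)$, $\mathfrak{sp}(W_1)$ or $\mathfrak{so}(W_1)$. In particular $G_{\ell,k,\G}$ has a quotient $PSL_n$, $PSp_n$ or $PSO_n$ with $n\ge k$.
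\end{thm}

The image of Galois is open in its Zariski closure, by a theorem of Bogomolov \cite{Bog}. Since $\dim V_k=O(k)$, the constituent in (ii) makes up a positive proportion of $V_k$, and $\dim W_2$ is bounded independently of $k$.

Tameness cannot be dropped from Theorem \ref{local}, as an example in \S2 shows. To reach every group we use $p$-adic coefficients.

\begin{thm}\label{all}
Let $\G$ be any noncongruence subgroup, and $p$ a denominator prime for one of its cusps. The largest dimension of an indecomposable summand of $\rho^\prim_{p,k,\G}\otimes\Qbar_p$, as a representation of $G_{p,k,\G}$, tends to infinity with $k$.
\end{thm}

\begin{cor}
For a subgroup $\G$ of finite index in $PSL_2(\Z)$ the following are equivalent.

(i) $\G$ is a congruence subgroup.

(ii) There is an integer $d$ with this property: for every $\ell$ there are infinitely many even $k$ such that $\rho_{\ell,k,\G}\otimes\Qbar_\ell$ is, on some open subgroup, a direct sum of representations of dimension at most $d$.
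\end{cor}

So noncongruence forms have no substitute for the Hecke operators. No algebraic correspondences, over any number field and with any coefficients, can cut the motives $M_{k,\G}$ into pieces of bounded rank for infinitely many $k$. We do not determine the whole of $G_{\ell,k,\G}$, and Theorem \ref{all} gives neither a rate of growth nor semisimplicity.

Theorem \ref{local} is proved in \S2, using vanishing cycles as in \cite{S3}. (For the geometric meaning of denominators see also Chen \cite{Ch}.) Theorem \ref{image} occupies \S\S3--4, where the purity argument extends that of \cite{S4}, and the use of Hodge-Tate weights follows Pink \cite{Pi}. In \S5 we prove Theorem \ref{all} by interpolating between large weight and large $p$-power level. The density statement used there is of the kind found in \cite{AW,EP}.

\section{Geometric part}

Fix an embedding $v\colon\Qbar\to\mathbb C_p$ and a prime $\ell\ne p$. We work over a finite extension $F$ of $\Q_p$, with integers $\mathcal O$, so large that inertia acts unipotently on the representations considered. All cohomology is geometric.

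For a representation $H$ of $\Gal(\overline F/F)$, let $N$ be the monodromy operator. Let $\Gr_wH$ be the sum of the generalised eigenspaces of weight $w$ of a fixed lift of geometric Frobenius. This is an exact functor of $H$, and $N$ maps $\Gr_w$ to $\Gr_{w-2}$. Call $H$ \emph{monodromy-pure} of weight $m$ if $N^s\colon\Gr_{m+s}H\to\Gr_{m-s}H$ is bijective for all $s>0$. In that case the number of Jordan blocks of $N$ of size $s+1$ is
\begin{equation}\label{blocks}
\dim\Gr_{m+s}H-\dim\Gr_{m+s+2}H .
\end{equation}

Let $U$ be the analytic subspace of $X_\G\otimes\mathbb C_p$ where $|1/j|<1$, and let $U^\circ$ be the complement in $U$ of the cusps. Put
\[
b(\G,v)=-\chi(U^\circ).
\]
Each component of $U$ is a wide open curve. If it has genus $g$, $e\ge1$ ends and $c\ge1$ cusps, it contributes $2g+e+c-2$ to $b(\G,v)$. Thus $b(\G,v)\ge0$, with equality exactly when every component is an open disc containing one cusp.

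\begin{lem}\label{b}
If $\G$ is a congruence subgroup then $b(\G,v)=0$. If $(\G,p)$ is tame then $b(\G,v)>0$ for some $v$ above $p$.
\end{lem}

\begin{proof}
For $\G=\G(M)$, Tate's uniformisation identifies each component of $U$ with the open unit disc with coordinate $q^{1/M}$. Passing to a quotient, we see that for any congruence subgroup the component through a cusp of width $n'$ is the open unit disc with coordinate $q^{1/n'}$.

Now let $(\G,p)$ be tame. Choose a cusp, a function $f$ and a place $v$ as in the definition. Let $n'$ be the width of the cusp for $\G'$ and $n=en'$ its width for $\G$, so that $p\nmid e$. Suppose that the component $U_0$ through this cusp is a disc containing no other cusp, and let $z$ be a coordinate centred at the cusp. Then $q^{1/n'}=\alpha z^e(1+h)$ on $U_0$, with $\alpha$ constant and $|h|<1$. As $p\nmid e$, this function has an $e$-th root $q^{1/n}$. The root is a finite map of degree one from $U_0$ to the open unit disc, hence an isomorphism. So the expansion of $f$ converges for $0<|q^{1/n}|<1$. Since $f$ is integral over $\Qbar[j]$, it stays bounded as $|q|\to1$. By Cauchy's inequalities its coefficients are bounded, a contradiction.
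\end{proof}

\begin{prop}\label{structure}
For every $\G$ and every even $k$, the space $V_k$ is monodromy-pure of weight $k+1$. If $k\ge4$, exactly $b(\G,v)$ of the Jordan blocks of $N$ have size greater than $2$, and each of these has size $k$, $k+1$ or $k+2$.
\end{prop}

Theorem \ref{local} follows from this and Lemma \ref{b}, applied to $\G$ and to $\G'$.

As an example, let $p\ge5$ and let $\G\subset\G(2)$ uniformise the curve $y^p=\lambda(1-\lambda)$. This group is noncongruence \cite[\S1]{CDT}. At any place, each component of $U$ is obtained from a disc in $X(2)$ by extracting the $p$-th root of a coordinate. So $b(\G,v)=0$ for all $v$, and there are no long blocks.

We turn to the proof of the Proposition. For $k=0$ it is classical, so let $k\ge2$ and put $m=k+1$. Assume for now that $\G\subset\G(M)$, with $M\ge3$ prime to $p$. Choose a regular strictly semistable model $\cX$ of $X_\G$ which maps to the smooth model $\cX(M)$ of $X(M)$, and in which the cusps are disjoint sections. Let $C$ be the part of the special fibre lying over the cusps of $\cX(M)$, and $Z$ the rest of the special fibre.

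\begin{lem}\label{model}
After enlarging $F$, the $k$-fold fibre power $P^\circ$ of the universal elliptic curve over the open modular curve $Y_\G$ has a smooth compactification $P$, with a projective strictly semistable model, such that:

(i) for every prime $\ell$, including $p$, $H^m(P,\Ql)$ is a direct sum of $V_k$ and of copies of $V_i((i-k)/2)$ with $i<k$ even, in multiplicities independent of $\ell$;

(ii) if $k\ge4$, and $S$ is a component of dimension at most $3$ of an intersection of components of the special fibre, then $H^2(S,\Ql)$ is spanned by divisor classes for $\ell\ne p$.
\end{lem}

\begin{proof}
Pull back the universal generalised elliptic curve from $\cX(M)$ to $\cX$, and take its $k$-fold fibre power. Its local equations have the form $x_iy_i=t$, where $t$ is a monomial in the equations of the special fibre and the cusps of $\cX$. It is therefore log smooth over $\mathcal O$. After a finite extension, a projective toroidal modification makes it strictly semistable, with normal crossings boundary \cite[\S1]{Sa}. Each new stratum is a torsor under a torus over an old one.

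(i) The components of $P-P^\circ$ are smooth, projective and stratified by tori, so they have no cohomology in the odd degree $m-2$. Hence $H^m(P)$ is the part of weight $m$ of $H^m(P^\circ)$. By the K\"unneth and Clebsch-Gordan formulae, $H^m(P^\circ)$ is a sum of $H^1(Y_\G,\cF_k)$ and of copies of $H^1(Y_\G,\cF_i)((i-k)/2)$. This gives (i).

(ii) The strata over $Z$ have dimension at least $k$, so $S$ lies over $C$. It therefore has a dense open subset $D\times\mathbb G_m^r$, with $D$ a point or a smooth affine curve. The $H^2$ of this subset has weights at least $3$. So $H^2(S)$ restricts to zero there, and is spanned by the classes of divisors in the complement.
\end{proof}

Let $D^{(a)}$ be the disjoint union of the $(a+1)$-fold intersections of components of the special fibre of this model. It has dimension $m-a$. The weight spectral sequence of \cite{RZ},
\begin{equation}\label{ss}
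E_1^{a,b}=\bigoplus_{i\ge\max(0,-a)}H^{b-2i}(D^{(a+2i)})(-i)\ \Longrightarrow\ H^{a+b}(P),
\end{equation}
degenerates at $E_2$, and its differentials $d_1$ are built from restriction and Gysin maps. We have $\Gr_wH^m(P)=E_2^{m-w,w}$, and $N^{m-w}$ is induced by the identity map $E_1^{w-m,2m-w}\to E_1^{m-w,w}$. We recall from \cite{RZ} why
\begin{equation}\label{extreme}
N^{m-w}\colon\Gr_{2m-w}H^m(P)\to\Gr_wH^m(P)\quad\text{is bijective for }w=0,1.
\end{equation}
Let $I$ be the image of $H^w(D^{(m-w-1)})$ in $H^w(D^{(m-w)})$. The map in question is the natural one $I^\perp\to H^w(D^{(m-w)})/I$, so we need the cup product to be nondegenerate on $I$. For $w=0$, the subspace $I$ is rational and the form is positive definite. For $w=1$, it comes from an abelian subvariety of the Jacobian of the curve $D^{(m-1)}$, and the form from a polarisation.

\begin{proof}[Proof of Proposition \ref{structure}]
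Let $\Psi$ be the complex of nearby cycles of $\iota_*\cF_k$ on $\cX$. By \cite{Bk}, $H^*(C,\Psi)=H^*(U,\iota_*\cF_k)$. We study $Z$ and $C$ in turn.

On $Z$ the sheaf $\cF_k$ is lisse, and there is an exact sequence
\[
0\to H^1_c(Z,\cF_k)\to H^1_c(Z,\Psi)\to\bigoplus_{\text{nodes }y}\cF_{k,y}(-1)
\to H^2_c(Z,\cF_k)\to H^2_c(Z,\Psi)\to0 .
\]
A component of $Z$ either dominates a component of the special fibre of $\cX(M)$, or is contracted to a point $x$. In the first case $\cF_k$ has no geometric invariants or coinvariants on it. Its $H^1_c$ then has weights $0$ and $k+1$, by Deligne's purity theorem. In the second case the component is proper and $\cF_k$ is constant on it.

Let $E_x$ be the set of nodes over $x$, let $S_x$ be the set of components contracted to $x$, and let $\partial_x\colon\Q^{E_x}\to\Q^{S_x}$ be the oriented incidence map. It is surjective, because every connected component of the fibre over $x$ meets a component which is not contracted. It follows that $H^2_c(Z,\Psi)=0$, and that $H^1_c(Z,\Psi)$ has weights among $0$, $k$, $k+1$, $k+2$, with
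\[
\Gr_{k+2}=\bigoplus_x\ker\partial_x\otimes\cF_{k,x}(-1),\qquad
\Gr_k=\bigoplus_x\coker\partial_x^{\,t}\otimes\cF_{k,x}.
\]
By the Picard-Lefschetz formula, $N\colon\Gr_{k+2}\to\Gr_k$ is induced, up to sign, by the standard scalar product on $\Q^{E_x}$. It is therefore bijective.

Next we show that $H^*(C,\Psi)$ has the following property:
\begin{equation}\label{P}
N\colon\Gr_w\to\Gr_{w-2}\quad\text{is bijective for }3\le w\le2k+1 .
\end{equation}
By the five lemma, it is enough to check this for the compactly supported cohomology of each stratum of $C$. The strata are the nodes, the reductions of the cusps, and the remaining open parts $D$ of the curves in $C$. On $U^\circ$, the sheaf $\cF_k$ is the $k$-th symmetric power of the Kummer extension of $\Ql(-1)$ by $\Ql$ given by $q$. For a constant $\alpha$ with $0<|\alpha|<1$, let $T_\alpha$ be its fibre at $q=\alpha$. This has weights $0,2,\dots,2k$, and $N$ acts on it with a single block.

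On $D$, the complex $\Psi$ is a lisse sheaf $\mathcal L$ with stalks of the form $T_\alpha$. The map $N\colon\mathcal L\to\mathcal L(-1)$ has kernel $\Ql$ and cokernel $\Ql(-k-1)$. The cohomology of its cone therefore has weights in $[0,2]\cup[2k+2,2k+4]$, which gives \eqref{P}.

The tube of a point stratum is an annulus, or a disc centred at a cusp. On it $q=\alpha z^n(1+h)$ with $|h|<1$, and $1+h$ has roots of all $\ell$-power orders. If $n\ne0$, the cohomology has only the weights $0$ and $2k+2$. If $n=0$, the tube is an annulus, $|\alpha|<1$, and the cohomology groups are $T_\alpha$ and $T_\alpha(-1)$. In each case \eqref{P} holds.

We now have an exact sequence
\[
H^0(U,\iota_*\cF_k)\to H^1_c(Z,\Psi)\to V_k\to H^1(U,\iota_*\cF_k)\to0,
\]
whose first term has weight $0$. Moreover $H^2(U,\iota_*\cF_k)=0$, since $H^2(X_\G,\iota_*\cF_k)=0$. The two computations above show that $N^s\colon\Gr_{m+s}V_k\to\Gr_{m-s}V_k$ is bijective for $1\le s\le k$. The case $s=k+1$ is \eqref{extreme} with $w=0$, and there are no weights outside $[0,2m]$. So $V_k$ is monodromy-pure. The sequence also gives
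\begin{equation}\label{top}
\Gr_wV_k=\Gr_wH^1(U,\iota_*\cF_k)\qquad(w\ge k+3).
\end{equation}
These conclusions extend to an arbitrary $\G$, by taking invariants under $\G/(\G\cap\G(M))$.

It remains to count blocks. Let $u$ be the number of components of $U$ and $c$ the number of cusps. The weights of $H^1(U^\circ,\Ql)$ are $0$, $1$, $2$; call their multiplicities $h_0$, $h_1$, $h_2$. On $U^\circ$ the sheaf $\cF_k$ is filtered with quotients $\Ql(-i)$, $0\le i\le k$. So in the Grothendieck group
\[
[H^1(U,\iota_*\cF_k)]-[H^0(U,\iota_*\cF_k)]
=\bigl([H^1(U^\circ,\Ql)]-u\bigr)\sum_{i=0}^k[\Ql(-i)]-c\,[\Ql(-k-1)].
\]
By \eqref{top}, for $k+3\le w\le2k+1$ the dimension of $\Gr_wV_k$ is $h_1$ if $w$ is odd, and $h_0+h_2-u$ if $w$ is even. By \eqref{blocks} there are no blocks of size $3,\dots,k-1$. For $k\ge4$ the number of blocks of size at least $3$ is
\[
\dim\Gr_{k+3}V_k+\dim\Gr_{k+4}V_k=h_0+h_1+h_2-u=b(\G,v).\qedhere
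\]
\end{proof}

\section{Number-theoretic part}

Here we prove Theorem \ref{image}(i), and reduce (ii) to a statement about Lie algebras. Put $V=V_k\otimes\Qbar_\ell$, and enlarge $K$ so that the Zariski closure of the image of $\Gal(\Qbar/K)$ is connected. As $V$ is not known to be semisimple, we must first see that the long blocks survive in its constituents. (Compare \cite[Proposition 3]{S4} and \cite[Lemma 1.4]{TY}.)

\begin{lem}\label{const}
Every irreducible constituent of $V$ is monodromy-pure of weight $k+1$ at $v$. The Jordan blocks of $N$ on $V$ have the same sizes and multiplicities as those on the sum of its constituents.
\end{lem}

\begin{proof}
Let $W\subset V$ be a subrepresentation. Its determinant is Hodge-Tate at the places above $\ell$, so it comes from an algebraic Hecke character. This character has weight $(k+1)\dim W$ at almost all places, and hence also at $v$. Therefore
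\[
\sum_{s>0}s\,\bigl(\dim\Gr_{k+1+s}W-\dim\Gr_{k+1-s}W\bigr)=0 .
\]
No term is positive, because $N^s$ is injective on $\Gr_{k+1+s}V$. So every term vanishes, and $W$ is monodromy-pure. The same follows for subquotients. The last assertion is then a consequence of \eqref{blocks}.
\end{proof}

Under the hypotheses of Theorem \ref{image}, the primitive part thus has an irreducible constituent $W$ on which $N$ has a block of size at least $k$, all its blocks having size $1$, $2$, $k$, $k+1$ or $k+2$. This proves (i).

For (ii) we use the Hodge-Tate weights. Let $G_\ell$ be the Zariski closure of the image of Galois on the semisimplification of $V_k$. It is connected and reductive. Call a rational cocharacter of $G_\ell$ \emph{admissible} if its weights on $V$ lie in $\{0,1\}$. The next result is Pink's \cite[\S3]{Pi}. We repeat his argument, since we need it for a direct summand of the cohomology of a variety.

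\begin{prop}\label{pink}
The rational cocharacter space of a maximal torus of $G_\ell$ is spanned by admissible elements.
\end{prop}

\begin{proof}
We use the following results of Serre \cite{Se1,LP}. The groups $G_{\ell'}$, for all primes $\ell'$, are connected and have the same rank. Moreover, for a set of places of density one, the semisimple part of Frobenius generates a Zariski dense subgroup of a maximal torus of $G_\ell$.

Choose such a place $v'$ of good reduction, of residue characteristic $\ell'\ne\ell$. Let $R\subset\Qbar$ be the set of Frobenius eigenvalues at $v'$, and $\Phi$ the multiplicative group they generate. Then $\Phi$ is the character group of the torus, so it is torsion-free, and $R$ is the set of weights of $V$. Let $A\subset\Hom(\Phi,\Q)$ be the span of the homomorphisms which map $R$ into $\{0,1\}$. This subspace is stable under $\Gal(\Qbar/\Q)$, which permutes $R$. We must show that it is the whole space.

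The $\ell'$-adic representation is crystalline at $v'$, and by \cite{KM} the linearised crystalline Frobenius also has the eigenvalues $R$. As $D_{\mathrm{cris}}$ is a fibre functor, this Frobenius defines a conjugacy class in $G_{\ell'}(\Qbar_{\ell'})$. Its semisimple part generates a torus $T$ with character group $\Phi$, and $T$ is maximal by the equality of ranks.

Let $G'\subset G_{\ell'}$ be the normal subgroup generated by the images of multiples of admissible cocharacters. Since $A$ is stable under the Weyl group, the rational cocharacter space of $T\cap G'$ is $A$. The Hodge-Tate cocharacters are multiples of admissible ones. So every representation of $G_{\ell'}/G'$ is crystalline at $v'$ with all Hodge-Tate weights zero. It is therefore unramified, and its crystalline Frobenius eigenvalues are units. Hence the $\ell'$-adic valuation $\nu\colon\Phi\to\Q$ lies in $A$, and so do its Galois conjugates.

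An element of $\Phi$ killed by all the conjugates of $\nu$ is a unit at every finite place, and its archimedean absolute values are all equal. It is therefore a root of unity, hence trivial. So the conjugates of $\nu$ span $\Hom(\Phi,\Q)$.
\end{proof}

Let $\g\subset\mathfrak{sl}(W)$ be the derived algebra of the image of $\Lie G_\ell$. It is semisimple, acts irreducibly, and contains $N$. By Proposition \ref{pink}, for each simple factor of $\g$ there is an admissible cocharacter with a nonzero component $y$ in that factor. Since $W$ is a tensor product of modules for the simple factors, $y$ has exactly two eigenvalues on $W$. Theorem \ref{image}(ii) is now a consequence of the following.

\begin{prop}\label{lie}
Let $k\ge8$, and let $\g\subset\mathfrak{sl}(W)$ be an irreducible semisimple Lie algebra over an algebraically closed field of characteristic zero. Suppose that:

(a) each simple factor of $\g$ contains a semisimple element with exactly two eigenvalues on $W$;

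(b) $\g$ contains a nilpotent element whose Jordan blocks have sizes in the set $\{1,2,k,k+1,k+2\}$, not all at most $2$.

\noindent Then $\g=\g_1\times\g_2$ and $W=W_1\otimes W_2$, where $\dim W_1\ge k$ and $\g_1$ is $\mathfrak{sl}(W_1)$, $\mathfrak{sp}(W_1)$ or $\mathfrak{so}(W_1)$.
\end{prop}

\section{Lie-theoretic part}

Embed the nilpotent element in a copy of $\mathfrak{sl}_2$ in $\g$, and write $S_a$ for the irreducible $\mathfrak{sl}_2$-module of highest weight $a$. Call an $\mathfrak{sl}_2$-module \emph{long} if its largest weight lies in $[k-1,k+1]$ and it contains no $S_a$ with $2\le a\le k-2$. Hypothesis (b) says that $W$ is long. A direct summand of a long module which contains the largest weight is again long.

\begin{lem}\label{long}
(i) If a tensor product is long, then so is one of its factors.

(ii) If $\bigwedge^rS_a$ is long, then $r\in\{1,a\}$ and $a\ge k-1$.
\end{lem}

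\begin{proof}
(i) By induction we may assume there are two factors $A$ and $B$, with largest weights $a\ge b$. The product contains $S_{a+b},S_{a+b-2},\dots,S_{a-b}$. This progression cannot jump over the interval $[2,k-2]$. So $a-b\ge k-1$, and $b\le1$. If $b=0$ then $A$ is long. If $b=1$ and $A$ contained $S_c$ with $2\le c\le k-2$, the product would contain $S_{c-1}$ and $S_{c+1}$. One of these is excluded, so $A$ is long in this case too.

(ii) Suppose that $2\le r\le a-1$, and let $t$ be the largest weight. The weights $t$, $t-2$, $t-4$ have multiplicities $1$, $1$, $2$, so $S_{t-4}$ occurs. But $t-4\in[k-5,k-3]$ is excluded. So $r\in\{1,a\}$, and the module is $S_a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lie}]
By Lemma \ref{long}(i), there is a simple factor $\g_1$ whose module $W_1$ is long. In particular $\dim W_1\ge k$. The irreducible modules on which a semisimple element has exactly two eigenvalues are known (\cite[\S3]{Se2}, \cite[1.3.9]{De2}). They are the standard modules of $\mathfrak{sp}_{2n}$ and $\mathfrak{so}_{2n}$, the exterior powers of the standard module of $\mathfrak{sl}_n$, and the spin and half-spin modules. We have to exclude two cases.

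Suppose that $\g_1=\mathfrak{sl}(E)$ and $W_1=\bigwedge^rE$, where $2\le r\le n-2$ and $n=\dim E$. Write $E=\bigoplus S_{a_i}$. Then $W_1$ is a sum of modules $\bigotimes\bigwedge^{r_i}S_{a_i}$, one of which is long. By the Lemma, $E=S_a\oplus E'$ with $a\ge k-1$. We can choose $r'$ with $2\le r'\le a-1$ and $0\le r-r'\le n-a-1$. The summand $\bigwedge^{r'}S_a\otimes\bigwedge^{r-r'}E'$ of $W_1$ then has a weight at least $2(a-1)>k+1$, which is impossible.

Suppose that $\g_1=\mathfrak{so}(E)$ and $W_1$ is a spin or half-spin module. Decompose $E$ as an orthogonal sum of modules $E_i$, each of the form $S_{2a}$ or $S_{2a-1}\oplus S_{2a-1}$. Then $W_1$ is a sum of tensor products of spin or half-spin modules of the $\mathfrak{so}(E_i)$. So one of the latter is long.

If $E_i=S_{2a}$, the weights of the spin module are $\pm1\pm2\pm\dots\pm a$. The largest, $t=a(a+1)/2$, is at least $7$, so $a\ge4$ and $t\ge10$. The weights $t$, $t-2$, $t-4$, $t-6$ have multiplicities $1$, $1$, $1$, $2$. Hence $S_{t-6}$ occurs, which is excluded because $4\le t-6\le k-5$.

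If $E_i=S_{2a-1}\oplus S_{2a-1}$, the half-spin modules are the even and odd parts of $\bigwedge^\bullet S_{2a-1}$. By Lemma \ref{long}(ii) the long one is the odd part, and $2a-1\ge k-1$. But then its summand $\bigwedge^3S_{2a-1}$ has the weight $3(2a-3)>k+1$, a contradiction.
\end{proof}

\section{$p$-adic part}

In this section $V_k$ has coefficients in $\Q_p$, unless we say otherwise. The symbols $N$ and $\Gr_w$ refer to the Weil-Deligne representation on $D_{\mathrm{pst}}(V_k)$. We first transfer the long block of \S2 to this setting.

\begin{prop}\label{padic}
Suppose that $\G\subset\G(p^a)$ with $p^a\ge3$, and that $b(\G,v)>0$. Then $N^{k-1}\ne0$ on $D_{\mathrm{pst}}(V_k(\G))$ for every even $k\ge4$.
\end{prop}

\begin{proof}
Let $\ell\ne p$. The $\ell$-adic representation has a block of size $k$, $k+1$ or $k+2$, so it has $\Gr_w\ne0$ for some $w\in\{1,2\}$. We claim that the same holds $p$-adically.

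Ochiai \cite{Oc} proved the following for a smooth proper variety over $F$. The alternating sum of the traces on $\ell$-adic cohomology, of an element of the Weil group of nonnegative degree, equals the corresponding sum for $D_{\mathrm{pst}}$ of $p$-adic cohomology. Since $p^a\ge3$, there is a universal elliptic curve over $Y_\G$, and $V_i$ is defined for odd $i$ also. Apply Ochiai's theorem to a smooth toroidal compactification of the $i$-fold fibre power. In the Grothendieck group, its cohomology is $\pm V_i$ plus a combination of Tate twists of the trivial representation and of the $V_{i'}$ with $i'<i$. The coefficients are the same for every prime. By induction on $i$, the Frobenius eigenvalues on $V_k$ are the same for $\ell$ and for $p$. This proves the claim.

Now take $M\ge3$ prime to $p$, and let $P$ be the variety of Lemma \ref{model} for $\G\cap\G(M)$. Then $V_k(\G)$ is a direct summand of $H^m(P)$, where $m=k+1$. So it is enough to prove that
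\[
N^{m-w}\colon\Gr_{2m-w}H^m(P)\to\Gr_wH^m(P)
\]
is bijective $p$-adically for $w=1,2$. By the semistable comparison theorem \cite{Ts}, we may compute with the crystalline version of the spectral sequence \eqref{ss}, which has the same formal properties \cite{Mo,Na}. For $w=1$, the proof of \eqref{extreme} applies unchanged.

For $w=2$, the terms involved are
\[
E_1^{a,2}=H^2(D^{(a)})\oplus H^0(D^{(a+2)})(-1),\qquad m-3\le a\le m-1,
\]
and their Poincar\'e duals. The varieties occurring have dimension at most $3$. By Lemma \ref{model}(ii) and the hard Lefschetz theorem, all these terms are spanned $\ell$-adically by algebraic cycles. They are therefore obtained by extension of scalars from groups of cycles modulo numerical equivalence. The same is true in crystalline cohomology, because the Betti numbers \cite{KM} and the intersection numbers are the same. So the map for $w=2$ comes from a single map of $\Q$-vector spaces, for $\ell$ and $p$ alike. It is bijective $\ell$-adically, by Proposition \ref{structure} and Lemma \ref{model}(i).
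\end{proof}

Put $\Delta=SL_2(\Z_p)$, with principal congruence subgroups $\Delta_n$. For a finite extension $L$ of $\Q_p$ and $n\ge2$, let $\cA_n$ be the Banach algebra of $L$-valued functions on $\Delta$ which are rigid analytic on each coset of $\Delta_n$. Translations act isometrically on $\cA_n$, and $\Delta_{n+2}$ acts trivially on its unit ball modulo $p^2$.

\begin{lem}\label{dense}
Let $a\ge1$, and let $\Sigma$ be an infinite set of positive even integers. For suitable $L$ and $n$, the closed subspace $\cB\subset\cA_n$ spanned by the matrix coefficients of the $\Sym^k$, $k\in\Sigma$, has the following property. For infinitely many even $k$, it contains the product of each matrix coefficient of $\Sym^k$ with the characteristic function of each coset of $\pm\Delta_a$.
\end{lem}

\begin{proof}
For $x,y\in\overline\Z_p$ put
\[
\phi(g)=g_{11}+xg_{12}+yg_{21}+xyg_{22}.
\]
Then $\phi^k$ is a matrix coefficient of $\Sym^k$. Choose $x$ and $y$ so that the residues of $1,x,y,xy$ are linearly independent over $\mathbb F_p$. Then $\phi$ takes unit values on $\Delta$, and there is an even $e$ such that $z=\phi^e$ is congruent to $1$ modulo $p^2$. Changing $x$ and $y$ modulo $p^2$, we may assume also that $1,x,y,xy$ are linearly independent over $\Q_p(\mu_e)$. Take $L=\Q_p(x,y)$.

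If $z(g)=z(g')$, then $g=\zeta g'$ for some $\zeta\in\mu_e$, and taking determinants gives $\zeta=\pm1$. So $z$ is injective on $\Delta/\pm1$. By compactness there is an $n\ge\max(a,2)$ such that $|z(g)-z(g')|>p^{-n}$ whenever $g$ and $g'$ lie in different cosets of $\pm\Delta_a$. On each coset of $\Delta_n$, the function $z$ is a constant plus a power series of norm at most $p^{-n}$. Polynomials are dense among the analytic functions on a finite union of disjoint closed discs. Hence the characteristic function $1_\Omega$ of any coset $\Omega$ of $\pm\Delta_a$ lies in the closure of $L[z]$ in $\cA_n$.

Infinitely many elements of $\Sigma$ lie in one class $k_0$ modulo $e$. Since $\|z-1\|\le p^{-2}$, the map $t\mapsto\phi^{k_0}z^t$ from $\Z_p$ to $\cA_n$ is given by a convergent power series. Its image in $\cA_n/\cB$ has infinitely many zeros, so it vanishes identically. Thus $\cB$ contains $\phi^kL[z]$, and hence $1_\Omega\phi^k$, for all $k\ge0$ congruent to $k_0$ modulo $e$. Finally $\cB$ is stable under left and right translation by $\Delta_a$, and the matrix coefficients of $\Sym^k$ form an irreducible $\Delta_a\times\Delta_a$-module.
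\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Suppose the theorem is false. The congruence part splits into pieces of dimension two. So there are an integer $d$ and an infinite set $\Sigma$ such that, for $k\in\Sigma$, the space $V_k(\G)\otimes\Qbar_p$ is a direct sum of subspaces of dimension at most $d$ stable under the Lie algebra of the image of Galois. Choose $a$ with $p^a\ge3$ such that $\G_a=\G\cap\G(p^a)$ is tame at $p$. We shall show that the Galois action on $V_k(\G)$ satisfies a polynomial identity, and then carry this identity over to $\G_a$.

Let $\tilde\G$ be the inverse image of $\G$ in $SL_2(\Z)$, and $\pi$ its profinite completion. This is the geometric fundamental group of the modular orbifold of $\tilde\G$. As base point take the Tate curve over the field of Puiseux series in $q$, so that $\Gal(\Qbar/K)$ acts on $\pi$. The subgroup $H=\Gal(\Qbar/K(\mu_{p^\infty}))$ acts trivially on the $p$-adic Tate module of the base point. It therefore preserves the homomorphism $\pi\to\Delta$.

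For a Banach space $B$ with a continuous isometric action of $\pi$ through its image in $\Delta$, let $Z^1(B)$ be the space of continuous $1$-cocycles $\pi\to B$, with the supremum norm. The group $H$ acts on it by precomposition, functorially in $B$. We also have $Z^1(B)=\Hom_{\tilde\G}(I,B)$, where $I$ is the augmentation ideal of $\Q[\tilde\G]$. Since $\tilde\G$ is virtually free, $I$ is finitely generated and projective. So if $B_0$ is a dense $\tilde\G$-stable subspace of $B$, then $\Hom_{\tilde\G}(I,B_0)$ is dense in $Z^1(B)$.

Take $\cB\subset\cA_n$ as in Lemma \ref{dense}. Let $\pi'\subset\pi$ be the inverse image of $\Delta_{n+2}$. A cocycle with values in the unit ball of $\cA_n$ modulo $p^2$ restricts to a homomorphism on $\pi'$. It therefore factors through the quotient of $\pi$ by the closure of $[\pi',\pi']\pi'^{\,p^2}$, which is a finite group. Let $H_0$ be the open subgroup of $H$ acting trivially on this finite group. For $h\in H_0$ we have $\|h-1\|\le p^{-2}$ on $Z^1(\cB)$, so $\log h$ is a bounded operator there. Let $\mathfrak A$ be the $L$-algebra without unit generated by these logarithms. We claim that
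\begin{equation}\label{PI}
x_0\Bigl(\sum_{\sigma\in\mathfrak S_{2d}}\operatorname{sgn}(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(2d)}\Bigr)x_{2d+1}=0
\qquad\text{for all }x_0,\dots,x_{2d+1}\in\mathfrak A .
\end{equation}
By density it is enough to check this on $Z^1(\Sym^k)$ for $k\in\Sigma$. This space is filtered by the coboundaries and the parabolic cocycles. The group $H$ acts trivially on the coboundaries, the middle quotient is $V_k(\G)$, and $H$ acts through a finite group on the top quotient, which comes from the cusps. So $x_{2d+1}$ maps every cocycle to a parabolic one. The bracketed sum kills $V_k(\G)$, by the Amitsur-Levitzki identity for $d\times d$ matrices. Finally $x_0$ kills the coboundaries. This proves \eqref{PI}.

By Lemma \ref{dense}, for infinitely many even $k$ the space $\cB$ contains the representation of $\tilde\G$ induced from the representation $\Sym^k$ of $\tilde\G\cap\pm\Delta_a$. By Shapiro's lemma, $V_k(\G_a)\otimes L$ is then an $H$-subquotient of $Z^1(\cB)$. So \eqref{PI} holds on it. Fix such a $k$ with $k\ge2d+3$, and let $\g$ be the Lie algebra of the image of $\Gal(\Qbar/K)$ on $V_k(\G_a)$.

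By \cite{Bog}, $\g$ is also the Lie algebra of the Zariski closure, and by purity it contains the scalars. The similitude character is a nonzero power of the cyclotomic character. So the Lie algebra $\mathfrak h$ of the image of $H$ is the symplectic part of $\g$, and $\g=\mathfrak h\oplus\Q_p$. Thus the image of $\mathfrak A$ contains $\mathfrak h$, and is stable under multiplication by $\g$.

Choose $v$ with $b(\G_a,v)>0$, by Lemma \ref{b}. Over $\Qbar_p$, identify the fibre functor $D_{\mathrm{pst}}$ with the standard one. Then $N$ lies in $\mathfrak h\otimes\Qbar_p$. The operator which acts as $w$ on $\Gr_w$ lies in $\g\otimes\Qbar_p$, since it is tangent to the Zariski closure of the group generated by Frobenius. The projection $e_w$ onto $\Gr_w$ is a polynomial in this operator. So we may substitute
\[
x_i=Ne_{w-2(2d+1-i)}\qquad(0\le i\le2d+1)
\]
in the multilinear identity \eqref{PI}. Only the identity permutation contributes, and we obtain $N^{2d+2}e_w=0$ for every $w$. Since $2d+2\le k-1$, this contradicts Proposition \ref{padic}.
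\end{proof}

\end{document}
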